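# Talagrand's convolution inequality beyond product measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Talagrand's convolution conjecture says that heat flow improves Markov's inequality at level $\eta$ by a factor $\sqrt{\log\eta}$, uniformly in the dimension. This is known for the Gaussian measure, the discrete cube and finite product spaces. We prove it for three classes of non-product semigroups satisfying a logarithmic Sobolev inequality: Langevin diffusions with Lipschitz drift, diffusions on closed manifolds under dimension-free curvature bounds, and Glauber dynamics with bounded interactions. The first case settles a problem left open by Gozlan, Li, Madiman, Roberto and Samson, with optimal dependence on all parameters. The others include spheres and the Ising model at every temperature above the critical one. We also show that the Bakry–Émery condition alone does not suffice, even on the real line. The main tool is a second-order Bismut argument.

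## 1. Introduction

Let $P_t=e^{tL}$ be a Markov semigroup, symmetric with respect to a probability measure $\mu$. Put
$$S_t(\eta)=\sup\Big\{\eta\,\mu(P_th\ge\eta):\ h\ge0,\ \int h\,d\mu=1\Big\}.$$
Markov's inequality gives $S_t\le1$. Talagrand [19] conjectured that on $\{-1,1\}^n$
$$S_t(\eta)\le \frac{C_t}{\sqrt{\log\eta}}\qquad(\eta>1),\tag{1}$$
with $C_t$ independent of $n$.

### Previous results

* For the Ornstein–Uhlenbeck semigroup, Ball, Barthe, Bednorz, Oleszkiewicz and Wolff [4] obtained a dimension-dependent bound. Eldan and Lee [11] proved (1) up to an iterated logarithm, which Lehec [15] removed.
* On the cube, Chen [7] proved (1) up to an iterated logarithm; see also [20]. Lu, Guo and Fang [16] proved the conjecture. Shaposhnikov [18] gave short proofs of the Gaussian and Boolean cases, with $C_t=O(t^{-1/2})$ as $t\to0$.
* Marsh [17] extended (1) to tensor powers of any irreducible finite Markov chain.
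* Gozlan, Li, Madiman, Roberto and Samson [13] asked how general the phenomenon is. For $L=\Delta-\nabla V\cdot\nabla$ with $0<c\le\nabla^2V\le C$, they proved (1) in dimension one, for even $V$, under extra conditions involving four derivatives of $V$. They list the case $n>1$ as unknown. They also conjecture the result for $V(x)=x^2/2+\cos x$, which their method does not reach.

To my knowledge, all previous dimension-free results concern product measures. Their proofs rely on the explicit Gaussian or product form of the transition kernel.

### Settings

Fix $K\ge0$. We consider three settings.

**(E) Euclidean diffusions.** Here $\mu=e^{-V}dx$ on $\mathbb R^n$, the gradient $\nabla V$ is $K$-Lipschitz, and $L=\Delta-\nabla V\cdot\nabla$. No convexity is assumed.

**(M) Manifolds.** Here $\mu=e^{-V}d\mathrm{vol}$ on a closed Riemannian manifold, $V$ is smooth, and $L=\Delta-\nabla V\cdot\nabla$. Let $R$ be the curvature tensor and $(e_i)$ an orthonormal basis at a point. Put $\mathrm{Ric}_V=\mathrm{Ric}+\nabla^2V$ and $D_j=\sum_i(\nabla_{e_i}R)(e_i,e_j)-R(\nabla V,e_j)$. We assume, for all tangent vectors $v,v_1,\dots,v_n$ at each point,
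$$|\mathrm{Ric}_Vv|\le K|v|,\qquad \sum_j\Big|\sum_iR(e_i,e_j)v_i\Big|^2\le K^2\sum_i|v_i|^2,\qquad \sum_j|D_jv|^2\le K^3|v|^2.\tag{2}$$

**(G) Glauber dynamics.** The state space is $(\mathbb Z/q\mathbb Z)^n$ with $q\ge2$. Let $\mathcal U$ be the set of vectors $u$ with exactly one nonzero coordinate, whose index is denoted $i(u)$. Put
$$\partial_ug(x)=g(x+u)-g(x),\qquad L=\sum_{u\in\mathcal U}c_u\partial_u,$$
where the rates satisfy $\mu(x)c_u(x)=\mu(x+u)c_{-u}(x+u)$. Let $a_{ij}$ be the maximum of $|\partial_v\log c_u(x)|$ over all $x,u,v$ with $i(u)=i$ and $i(v)=j$. We assume
$$|\log c_u|\le K,\qquad \max_i\sum_ja_{ij}\le K,\qquad \max_j\sum_ia_{ij}\le K.\tag{3}$$

We say that $\mathrm{LSI}(\rho)$ holds if $\rho\,\mathrm{Ent}_\mu(g^2)\le-2\int gLg\,d\mu$ for all $g$ in the domain of $L$. The letters $C,c$ denote positive universal constants unless stated otherwise.

### New results

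**Theorem 1.** *Assume $\mathrm{LSI}(\rho)$ with $\rho>0$, and let $t>0$, $\eta>1$. In settings (E) and (M),*
$$S_t(\eta)\le C\Big(1+\frac{K+1/t}{\rho}\Big)^{1/2}\frac1{\sqrt{\log\eta}}.$$
*In setting (G),*
$$S_t(\eta)\le C(K,q,t)\Big(1+\frac1\rho\Big)^{1/2}\frac1{\sqrt{\log\eta}}.$$

**Corollary 2.** *Inequality (1) holds with a constant independent of the dimension in each of the following cases.*

1. *Potentials on $\mathbb R^n$ with $\rho I\le\nabla^2V\le KI$, for fixed $0<\rho\le K$.*
2. *The potential $V(x)=\sum_i(x_i^2/2+\cos x_i)+\mathrm{const}$.*
3. *Heat flow on a compact connected symmetric space with $\mathrm{Ric}=\rho I$, $\rho>0$. Here $C_t=C\sqrt{1+1/(\rho t)}$. This includes the unit spheres $S^n$, $n\ge2$, with $\rho=n-1$.*
4. *Heat-bath dynamics for the nearest-neighbour ferromagnetic Ising model on finite subsets of $\mathbb Z^d$, with free boundary and zero field, for any fixed $d$ and $\beta<\beta_c(d)$. The constant is independent of the volume.*

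Theorem 1 follows from a comparison with small-set expansion that needs no functional inequality. For $0<\delta<1$ put
$$\Theta_t(\delta)=\sup\Big\{\delta^{-1}\|P_tg\|_{L^2(\mu)}^2:\ 0\le g\le1,\ \int g\,d\mu\le\delta\Big\}\in[\delta,1].$$

**Theorem 3.** *In each of the three settings, for every $t>0$ there are $T\in(0,t]$ and $A<\infty$ such that*
$$S_t(\eta)\le A\Big(\log\frac1{\Theta_T(1/\eta)}\Big)^{-1/2}\qquad(\eta>1).$$
*In (E) and (M), $T=\min\{t,1/(5K)\}$ and $A$ is universal. In (G), $T$ and $A$ depend only on $K,q,t$. Conversely, for every $\varepsilon>0$,*
$$\Theta_t(\delta)\le\varepsilon+\varepsilon^{-1}S_t(\varepsilon/\delta).$$

Thus, over a family of models with common $K$ and $q$, we have $S_t(\eta)\to0$ uniformly for every $t>0$ if and only if $\Theta_t(\delta)\to0$ uniformly for every $t>0$.

The last theorem shows that the Euclidean bound is optimal and that the upper bound on the Hessian cannot be dropped.

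**Theorem 4.** *Let $0<\rho\le K$.*

*(a) There is a smooth potential on $\mathbb R$ with $\rho\le V''\le K$ such that, for every $t>0$,*
$$\limsup_{\eta\to\infty}\sqrt{\log\eta}\;S_t(\eta)\ge c\Big(\frac{K+1/t}{\rho}\Big)^{1/2}.$$

*(b) There is a smooth potential on $\mathbb R$ with $V''\ge\rho$ such that $\limsup_{\eta\to\infty}S_t(\eta)\ge c$ for every $t>0$.*

Setting (G) contains the cube, so we also obtain another proof of Talagrand's original conjecture. We do not optimize the constant in (G), and on the cube it is worse than that of [18].

### Method

The starting point is the second-order Bismut method of Cheng, Thalmaier and Wang [8], which builds on [2, 6, 12]. Their formula for $LP_tf$ pairs the gradient with a stochastic integral and then integrates by parts again. An iterated stochastic integral appears, and the Ricci tensor is never differentiated. They also use Hilbert–Schmidt Hessian bounds to control Fisher information by duality.

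We use both ideas in semigroup form, which also makes sense for jump processes. No theorem of [8] is needed. Two first-order steps give a dimension-free second-order bound without third derivatives of $V$ (Lemma 5). A twofold martingale expansion turns it into a square-function estimate (Proposition 6). This estimate replaces the log-Hessian bound of [11, 15] and the explicit bridge computations of [7, 16, 17].

The truncated logarithm in Section 4 is an analytic counterpart of the stopped energy used in [11, 15]. The one-sided chain rule (12) is a smooth form of a sign observation that also appears in [18].

## 2. A common calculus

We define *fields of rank $k$* as follows.

* In (E), assume until Section 5.1 that $V$ is smooth and that each derivative of order at least two is bounded. Only the bound on $\nabla^2V$ will enter the estimates. A field is a smooth map $\mathbb R^n\to(\mathbb R^n)^{\otimes k}$ that is bounded together with each of its derivatives. The operator $L$ acts componentwise.
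* In (M), a field is a smooth tensor field, $\nabla$ is the Levi-Civita connection, and $L=\operatorname{tr}\nabla^2-\nabla_{\nabla V}$.
* In (G), a field is a function with values in $(\mathbb R^{\mathcal U})^{\otimes k}$, and $L$ acts componentwise. We put $(\nabla\phi)_u=b_u\partial_u\phi$ with $b_u=\sqrt{c_u/2}$.

All tensor norms are Hilbert–Schmidt norms. In each case $P_s=e^{sL}$ preserves fields and is symmetric in $L^2(\mu)$, and
$$L\langle\phi,\psi\rangle=\langle L\phi,\psi\rangle+\langle\phi,L\psi\rangle+2\langle\nabla\phi,\nabla\psi\rangle.\tag{4}$$
In particular, $\int\langle L\phi,\psi\rangle d\mu=-\int\langle\nabla\phi,\nabla\psi\rangle d\mu$.

In (E), differentiating the stochastic flow shows that each spatial derivative of $P_s\phi$ is bounded, locally uniformly in $s$. Integration by parts with a cutoff gives $|\nabla V|\in L^2(\mu)$. Hence the time derivatives below exist in $L^2(\mu)$. In (M) and (G) this is immediate.

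Write $\mathcal C=\nabla L-L\nabla$. Then
$$\frac d{d\theta}P_{\tau-\theta}\nabla P_\theta\phi=P_{\tau-\theta}\,\mathcal CP_\theta\phi.\tag{5}$$
These identities are preserved when $(L,\nabla)$ is replaced by $(TL,\sqrt T\,\nabla)$, which replaces $\mathcal C$ by $T^{3/2}\mathcal C$. Sections 2–4 apply to any such rescaled pair.

Fix a scalar field $f$ with $\inf f>0$ and $\int f\,d\mu=1$. Put $f_s=P_sf$ and
$$\langle\phi,\psi\rangle_s=\int\langle\phi,\psi\rangle f_s\,d\mu,\qquad \|\phi\|_s^2=\langle\phi,\phi\rangle_s,\qquad \|\phi\|_{s,*}^2=\int\frac{|\phi|^2}{f_s}\,d\mu.$$
The two norms are dual under the $L^2(\mu)$ pairing. Differentiating $\langle P_\sigma\phi,P_\sigma\psi\rangle_{s-\sigma}$ and using (4) gives, for $0\le\tau\le s$,
$$\langle\phi,\psi\rangle_s=\langle P_\tau\phi,P_\tau\psi\rangle_{s-\tau}+2\int_0^\tau\langle\nabla P_\sigma\phi,\nabla P_\sigma\psi\rangle_{s-\sigma}\,d\sigma.\tag{6}$$
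Taking $\psi=\phi$, and then using duality, we obtain
$$\|P_\tau\phi\|_{s-\tau}\le\|\phi\|_s,\qquad \|P_\tau\phi\|_{s+\tau,*}\le\|\phi\|_{s,*}.\tag{7}$$

In Sections 3 and 4 we make two assumptions for $0\le s\le2$. They are verified, after rescaling, in Section 5.

**(C)** For fields $\phi$ of rank at most 2 and scalar fields $g$,
$$\|\mathcal C\phi\|_s\le\|\nabla\phi\|_s+\|\phi\|_s,\qquad \|\mathcal Cg\|_{s,*}\le\|\nabla g\|_{s,*}.$$

**(H)** In setting (G), $f_s(x+u)\le Hf_s(x)$ for all $x,u$. In (E) and (M) nothing is assumed, and we put $H=1$.

## 3. Second-order estimates

**Lemma 5.** *Let $\sigma,\tau\ge0$ and $0<a=\sigma+\tau\le s\le2$. If $\phi$ has rank at most 2, then*
$$\|P_\sigma\nabla P_\tau\phi\|_{s-a}\le\frac5{\sqrt a}\|\phi\|_s,\qquad \|\nabla P_a\phi-P_a\nabla\phi\|_{s-a}\le3\|\phi\|_s.\tag{8}$$
*If $\phi$ has rank at most 1, then*
$$\|\nabla P_\sigma\nabla P_\tau\phi\|_{s-a}\le\frac Ca\|\phi\|_s.\tag{9}$$

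For diffusions, the cases $\sigma=0$ and $\tau=0$ of the first inequality correspond to the formulae of Bismut [6] and Driver [10].

*Proof.* Normalize $\|\phi\|_s=1$. For $0\le\theta\le a$ put
$$\Gamma(\theta)=P_{a-\theta}\nabla P_\theta\phi,\qquad p(\theta)=\|\nabla P_\theta\phi\|_{s-\theta}.$$
By (6), $\int_0^ap^2\le1/2$. By (5), (7) and (C),
$$\|\Gamma(\theta)\|_{s-a}\le p(\theta),\qquad \|\Gamma'(\theta)\|_{s-a}\le p(\theta)+1.$$
So the curve $\Gamma$ has length at most $\sqrt{a/2}+a\le3$, and it contains a point of norm at most $(2a)^{-1/2}$. Since $(2a)^{-1/2}+3\le5a^{-1/2}$ for $a\le2$, both parts of (8) follow.

For (9), suppose first that $\sigma\ge\tau$. Write the field as $\nabla P_{\sigma/2}(P_{\sigma/2}\nabla P_\tau\phi)$. Two applications of (8) bound its norm by $50/\sigma\le100/a$.

Suppose next that $\sigma<\tau$. Integrate (5) over $[\tau/2,\tau]$ and apply $\nabla P_\sigma$:
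$$\nabla P_\sigma\nabla P_\tau\phi=\nabla P_{\sigma+\tau/2}\nabla P_{\tau/2}\phi+\int_{\tau/2}^\tau\nabla P_{\sigma+\tau-\theta}\,\mathcal CP_\theta\phi\,d\theta.$$
By (C) and (8), $\|\mathcal CP_\theta\phi\|_{s-\theta}\le5\theta^{-1/2}+1$. Applying (8) to the outer gradient, we bound the norm by
$$\frac{50}\tau+\int_{\tau/2}^\tau\frac5{\sqrt{\tau-\theta}}\Big(\frac5{\sqrt\theta}+1\Big)d\theta\le\frac{50}\tau+C.$$
Since $a/2\le\tau\le2$, this proves (9). ∎

**Proposition 6.** *For every scalar field $\Psi$,*
$$\int_0^1\|P_r(f_1\nabla\Psi)\|_{1+r,*}^2\,dr\le C\int\Psi^2f_1\,d\mu.$$

*Proof.* Normalize $\int\Psi^2f_1\,d\mu=1$. Put
$$\xi=\nabla\Psi,\qquad \gamma(\tau)=\|P_\tau\xi\|_{1-\tau},\qquad z(r)=\|P_r(f_1\xi)\|_{1+r,*}.$$
By (8), $\gamma(\tau)\le\|\nabla P_\tau\Psi\|_{1-\tau}+3$. Hence (6) gives $\|\gamma\|_{L^2(0,1)}\le4$.

Fix $0<r\le1$. By duality and symmetry, $z(r)$ is the supremum of $\langle\xi,P_rw\rangle_1$ over fields $w$ of rank one with $\|w\|_{1+r}\le1$. Apply (6) over a time interval of length $r$. Then apply it again to the integrand, over the remaining time:
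$$\begin{aligned}
\langle\xi,P_rw\rangle_1={}&\langle P_r\xi,P_{2r}w\rangle_{1-r}
+2\int_0^r\langle P_{r-\tau}\nabla P_\tau\xi,\ P_{r-\tau}\nabla P_{\tau+r}w\rangle_{1-r}\,d\tau\\
&+4\int_0^r\!\!\int_0^{r-\tau}\langle\nabla P_\sigma\nabla P_\tau\xi,\ \nabla P_\sigma\nabla P_{\tau+r}w\rangle_{1-\tau-\sigma}\,d\sigma\,d\tau.
\end{aligned}\tag{10}$$
For diffusions, (10) is the Itô isometry for an expansion into a conditional mean, a single stochastic integral and an iterated one.

The first term is at most $\gamma(r)$. Lemma 5 applied to $w$, with $s=1+r$, gives
$$\|P_{r-\tau}\nabla P_{\tau+r}w\|_{1-r}\le\frac C{\sqrt r},\qquad \|\nabla P_\sigma\nabla P_{\tau+r}w\|_{1-\tau-\sigma}\le\frac Cr.$$
Applied to $P_{\tau/2}\xi$, with $s=1-\tau/2$, it gives
$$\|P_{r-\tau}\nabla P_\tau\xi\|_{1-r}\le\frac{C\gamma(\tau/2)}{\sqrt r},\qquad \|\nabla P_\sigma\nabla P_\tau\xi\|_{1-\tau-\sigma}\le\frac{C\gamma(\tau/2)}{\sigma+\tau}.$$
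Insert these bounds in (10), integrate in $\sigma$, and substitute $\tau=\theta r$:
$$z(r)\le\gamma(r)+C\int_0^1\gamma(\theta r/2)\Big(1+\log\frac1\theta\Big)d\theta.$$
The function $r\mapsto\gamma(\theta r/2)$ has norm at most $4\sqrt{2/\theta}$ in $L^2(0,1)$. Minkowski's inequality now gives
$$\|z\|_{L^2(0,1)}\le4+C\int_0^1\theta^{-1/2}\Big(1+\log\frac1\theta\Big)d\theta,$$
and the integral equals 6. ∎

The second-order step is what makes this integral converge. A single application of (6) leads instead to $\int_0^1d\theta/\theta$.

## 4. From the square function to tails

Fix $\eta>1$. Choose a smooth nondecreasing function $\Phi$ on $[0,\infty)$ that equals $0$ on $[0,\eta/2]$ and $\eta/2$ on $[\eta,\infty)$. Then $\Phi(\zeta)\le\zeta$. Put
$$F=f_1,\qquad G=\Phi(F),\qquad m=\int G\,d\mu,$$
so that $\frac\eta2\,\mu(F\ge\eta)\le m\le1$.

**Proposition 7.** *Let $0<\lambda\le\eta$ and $\ell=\log(\eta/\lambda)$. Then*
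$$m\ell\le\log3+\lambda^{-1/2}\|P_1G\|_{L^2(\mu)}+C_H\sqrt\ell,$$
*where $C_H$ depends only on $H$.*

*Proof.* Write $F_r=P_rF$, $G_r=P_rG$ and $y(r)=\|\nabla G_r\|_{1+r,*}$.

**Step 1.** We prove that
$$\int_0^1y(r)^2\,dr\le C_H.\tag{11}$$
Let $\chi(\zeta)=\int_0^\zeta\Phi'(s)\,ds/s$ and $\Psi=\chi(F)$. Then $0\le\Psi\le1$. By Proposition 6, the function $z(r)=\|P_r(F\nabla\Psi)\|_{1+r,*}$ satisfies $\int_0^1z^2\le C$. By (5),
$$\nabla G_r=P_r\nabla G+E_r,\qquad E_r=\int_0^rP_{r-\theta}\,\mathcal CG_\theta\,d\theta.$$
By (7) and (C), $\|E_r\|_{1+r,*}\le\int_0^ry$.

In (E) and (M), the chain rule gives $\nabla G=F\nabla\Psi$. Hence $y(r)\le z(r)+\int_0^ry$.

In (G) we use instead, for all $\zeta_0,\zeta_1>0$,
$$\Phi(\zeta_1)-\Phi(\zeta_0)-\zeta_0\big(\chi(\zeta_1)-\chi(\zeta_0)\big)=\int_{\zeta_0}^{\zeta_1}(s-\zeta_0)\chi'(s)\,ds\ge0.\tag{12}$$
Thus $\nabla G\ge F\nabla\Psi$ componentwise. Since $P_r$ preserves order, $\nabla G_r\ge P_r(F\nabla\Psi)+E_r$. The componentwise negative part therefore satisfies
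$$\|(\nabla G_r)_-\|_{1+r,*}\le z(r)+\int_0^ry.$$
The involution $(x,u)\mapsto(x+u,-u)$ preserves $\mu(x)c_u(x)$ and changes the sign of $\partial_uG_r(x)$. It changes $F_r(x)$ by a factor of at most $H$. Hence $y(r)^2\le(1+H)\|(\nabla G_r)_-\|_{1+r,*}^2$.

In all three settings, then, $y(r)\le B\big(z(r)+\int_0^ry\big)$ with $B=\sqrt{1+H}$. Gronwall's lemma gives $y(r)\le Bz(r)+B^2e^B\int_0^1z$, and (11) follows.

**Step 2.** Define
$$\kappa(\zeta)=\log(1+\zeta/\lambda)-\log(1+\zeta/\eta).$$
This function is concave and satisfies
$$0\le\kappa(\zeta)\le\min\{\ell,\sqrt{\zeta/\lambda}\},\qquad 0\le\kappa'(\zeta)\le1/\zeta,\qquad \kappa(\eta/2)\ge\ell-\log3.\tag{13}$$
The bound on $\kappa'$ gives
$$F_r|\nabla\kappa(F_r)|^2\le H\langle\nabla\kappa(F_r),\nabla F_r\rangle.$$
For diffusions this is the chain rule. In (G) it follows on each edge from the mean value theorem and (H).

Let $\hat\kappa(\zeta)=\int_0^\zeta\kappa$, so that $0\le\hat\kappa(\zeta)\le\ell\zeta$. Since
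$$\frac d{dr}\int\hat\kappa(F_r)\,d\mu=-\int\langle\nabla\kappa(F_r),\nabla F_r\rangle\,d\mu,$$
we obtain
$$\int_0^1\|\nabla\kappa(F_r)\|_{1+r}^2\,dr\le H\int\hat\kappa(F)\,d\mu\le H\ell.\tag{14}$$

**Step 3.** Concavity gives $\kappa'(F_r)LF_r\ge L\kappa(F_r)$ in all three settings. Since $G_r\ge0$,
$$\frac d{dr}\int G_r\,\kappa(F_r)\,d\mu\ge-2\int\langle\nabla G_r,\nabla\kappa(F_r)\rangle\,d\mu\ge-2y(r)\,\|\nabla\kappa(F_r)\|_{1+r}.$$
Integrate over $[0,1]$ and use (11), (14) and Cauchy–Schwarz:
$$\int G\,\kappa(F)\,d\mu\le\int G_1\,\kappa(F_1)\,d\mu+C_H\sqrt\ell.$$
By (13), the left side is at least $m(\ell-\log3)$. Also by (13),
$$\int G_1\kappa(F_1)\,d\mu\le\lambda^{-1/2}\int G_1\sqrt{F_1}\,d\mu\le\lambda^{-1/2}\|G_1\|_{L^2(\mu)}.$$
Since $m\le1$, the proposition follows. ∎

## 5. Proof of Theorem 3

We return to the original time scale. Let $h$ be a probability density with respect to $\mu$, and put $G=\Phi(P_th)$ and $m=\int G\,d\mu$. We will show that, for $0<\lambda\le\eta$ and $\ell=\log(\eta/\lambda)$,
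$$m\ell\le\log3+\lambda^{-1/2}\|P_TG\|_{L^2(\mu)}+A_0\sqrt\ell,\tag{15}$$
where $T$ and $A_0$ have the dependence stated in Theorem 3. This is Proposition 7 for the pair $(TL,\sqrt T\nabla)$ and the density $f=P_{t-T}h$. So we must verify (C) and (H), and remove the regularity assumptions.

### 5.1. Diffusions

First let $h$ be a field with $\inf h>0$. The Ricci commutation identity gives
$$-(\mathcal C\phi)(e_j)=\nabla_{\mathrm{Ric}_Ve_j}\phi+2\sum_iR(e_i,e_j)\nabla_{e_i}\phi+D_j\phi.$$
Here $R(e_i,e_j)$ and $D_j$ act on a tensor of rank $k$ as the sum of their actions on its $k$ slots. In (E) only the first term is present, with $\mathrm{Ric}_V=\nabla^2V$.

Tensoring with an identity does not change the norm of an operator between Hilbert spaces. So (2) gives, pointwise,
$$|\mathcal C\phi|\le(1+2k)K|\nabla\phi|+kK^{3/2}|\phi|.$$
With $T=\min\{t,1/(5K)\}$, the rescaled pair satisfies both parts of (C). Hence (15) holds with a universal $A_0$.

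Now let $V$ in (E) have only a $K$-Lipschitz gradient. Convolve $V$ with a smooth even probability density supported in the ball of radius $\varepsilon$. The resulting potential $V_\varepsilon$ has the regularity assumed in Section 2, with the same $K$, and
$$|V_\varepsilon-V|\le K\varepsilon^2/2,\qquad |\nabla V_\varepsilon-\nabla V|\le K\varepsilon.$$
After normalization, $d\mu_\varepsilon/d\mu\to1$ uniformly. Drive both diffusions by the same Brownian motion from the same point. By Gronwall's lemma, their distance at time $s$ is at most $\varepsilon(e^{Ks}-1)$. Thus $P_s^\varepsilon g\to P_sg$ uniformly for bounded Lipschitz $g$. This applies to $h$ and to $G$. So (15), applied to $V_\varepsilon$ and $h/\int h\,d\mu_\varepsilon$, passes to the limit.

Finally, approximate an arbitrary density $h$ in $L^1(\mu)$ by densities that are fields with positive infimum. Since $\Phi$ is bounded and Lipschitz, the corresponding functions $G$ converge in $L^1$ and in $L^2$. This proves (15) in (E) and (M).

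### 5.2. Glauber dynamics

We need a comparison of transition probabilities at neighbouring states. It requires no high-temperature assumption.

**Lemma 8.** *Under (3), for every $s>0$ there is $H_0=H_0(K,q,s)$ such that the transition probabilities satisfy $p_s(o,x)\le H_0\,p_s(o,y)$ whenever $x$ and $y$ differ at one site.*

*Proof.* In this proof, constants $C$ may depend on $K,q,s$. Let $\mathbb Q$ be the law on $[0,s]$ of the chain started at $o$ with all rates equal to one. Its coordinate paths $\omega_i$ are independent. The number $N_i$ of jumps of $\omega_i$ is Poisson with mean $(q-1)s$. The law of our chain has density
$$W(\omega)=\prod_{\text{jumps }(\tau,u)}c_u(\omega(\tau-))\cdot\exp\Big(-\int_0^s\sum_u\big(c_u(\omega(\tau))-1\big)d\tau\Big)$$
with respect to $\mathbb Q$.

Suppose that $\omega'$ is obtained from $\omega$ by replacing the $j$-th coordinate path by one with $N_j'$ jumps. Simultaneous jumps have probability zero in what follows. By (3),
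$$|\log W(\omega)-\log W(\omega')|\le K(N_j+N_j')+Y_j+sqKe^K,\qquad Y_j=\sum_{i\ne j}a_{ij}N_i.\tag{16}$$

Conditioning $\mathbb Q$ on $\omega(s)=x$ gives a product measure $\mathbb Q^x=\bigotimes_i\mathbb Q_i^{x_i}$. Each one-site conditioning event has probability at least $p_*=(1-e^{-qs})/q$. Hence each exponential moment of $N_j$ under $\mathbb Q_j^{x_j}$ is bounded uniformly in $j,o,x$. The bridge of our chain from $o$ to $x$ is $\mathbb P^x=W\mathbb Q^x/\mathbb Q^x[W]$, where brackets denote expectation.

Under $\mathbb P^x$, condition on all coordinate paths other than $\omega_j$. The conditional density of $\omega_j$ with respect to $\mathbb Q_j^{x_j}$ is
$$\frac{W(\omega)}{\int W(\omega')\,d\mathbb Q_j^{x_j}(\omega_j')}\le Ce^{KN_j+Y_j},$$
by (16) and Jensen's inequality. So the conditional expectation of $e^{2KN_j}$ is at most $Ce^{Y_j}$. Applying Jensen's inequality again and averaging gives
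$$2K\,\mathbb P^x[N_j]\le C+\mathbb P^x[Y_j]\le C+K\max_i\mathbb P^x[N_i].$$
These expectations are finite. Maximizing over $j$ yields $K\max_i\mathbb P^x[N_i]\le C$, and hence $\mathbb P^x[Y_j]\le C$.

Now let $y$ differ from $x$ only at $j$. Draw $\omega$ from $\mathbb P^x$, and draw $\omega_j'$ independently from $\mathbb Q_j^{y_j}$. By Jensen's inequality, (16) and the bounds just proved,
$$\frac{\mathbb Q^y[W]}{\mathbb Q^x[W]}=\mathbb E\,\frac{W(\omega')}{W(\omega)}\ge e^{-C}.$$
Since $p_s(o,x)=\mathbb Q(\omega(s)=x)\,\mathbb Q^x[W]$, we conclude that $p_s(o,y)\ge p_*e^{-C}p_s(o,x)$. ∎

Put $H=e^{4K}H_0(K,q,t/2)$. For $s\ge t/2$, the measure $(P_sh)\mu$ is a mixture of the measures $p_{t/2}(o,\cdot)$. By reversibility, $\mu$ changes by a factor of at most $e^{2K}$ along an edge. Hence each of the weights
$$P_sh,\qquad(P_sh)\mu,\qquad\mu/P_sh\qquad(s\ge t/2)\tag{17}$$
is positive and changes by a factor of at most $H$ along an edge.

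The operators $\partial_u$ commute, so the discrete product rule gives
$$(\mathcal C\phi)_v(x)=b_v(x)\sum_u\partial_vc_u(x)\,\partial_u\phi(x+v)-\sum_uc_u(x)\,\partial_ub_v(x)\,\partial_v\phi(x+u).$$
Put $\alpha_{uv}=a_{i(u)i(v)}$. This matrix has row and column sums at most $qK$. Moreover $|\partial_vc_u|\le e^K\alpha_{uv}$ and $|\partial_ub_v|\le e^K\alpha_{vu}$. Cauchy–Schwarz gives
$$|\mathcal C\phi(x)|^2\le C(K,q)\sum_{u,v}\alpha_{uv}\,|\partial_u\phi(x+v)|^2.$$
Multiply by a weight $\pi$ from (17), sum over $x$, and shift $x$ by $v$. Since $b_u^2\ge e^{-K}/2$, we obtain
$$\sum_x\pi(x)|\mathcal C\phi(x)|^2\le\Lambda^2\sum_x\pi(x)|\nabla\phi(x)|^2$$
for some $\Lambda=\Lambda(K,q,t)\ge1$.

Take $T=\min\{t/2,1/\Lambda\}$. Since $t-T\ge t/2$, the rescaled pair and $f=P_{t-T}h$ satisfy (C) and (H). This proves (15) in (G).

### 5.3. Conclusion

Choose $\lambda=\eta\,\Theta_T(1/\eta)$. The function $G/\eta$ is admissible in the definition of $\Theta_T(1/\eta)$, so $\|P_TG\|_{L^2(\mu)}^2\le\lambda$. Then (15) gives $m\ell\le3+A_0\sqrt\ell$. Together with $m\le1$, this yields
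$$\eta\,\mu(P_th\ge\eta)\le2m\le\frac{2(3+A_0)}{\sqrt\ell},\qquad\ell=\log\frac1{\Theta_T(1/\eta)}.$$

For the converse, let $0\le g\le1$ and $\int g\,d\mu\le\delta$. Since $g/\delta$ is dominated by a probability density,
$$\int(P_tg)^2d\mu\le\varepsilon\delta+\mu(P_tg\ge\varepsilon)\le\varepsilon\delta+\frac\delta\varepsilon S_t(\varepsilon/\delta).$$
This completes the proof of Theorem 3. ∎

## 6. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* By Gross's theorem [14], $\mathrm{LSI}(\rho)$ implies
$$\|P_Tg\|_{L^2(\mu)}\le\|g\|_{L^p(\mu)},\qquad p=1+e^{-2\rho T}.$$
See [3, Chapter 5] for diffusions and [9] for finite reversible chains. Hence $\Theta_T(\delta)\le\delta^{2/p-1}=\delta^{\tanh(\rho T)}$. Since $1/\tanh x\le1+1/x$, Theorem 3 gives
$$S_t(\eta)\le A\Big(1+\frac1{\rho T}\Big)^{1/2}\frac1{\sqrt{\log\eta}}.$$
Inserting the values of $T$ and $A$ proves the theorem. ∎

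*Proof of Corollary 2.* We use three standard facts [3, Chapter 5]:

* The Bakry–Émery condition $\mathrm{Ric}_V\ge\rho$ implies $\mathrm{LSI}(\rho)$.
* $\mathrm{LSI}(\rho)$ is stable under products.
* Adding a function of oscillation $b$ to $V$ turns $\mathrm{LSI}(\rho)$ into $\mathrm{LSI}(e^{-b}\rho)$.

Part 1 is then immediate. Part 2 holds with $K=2$ and $\rho=e^{-2}$.

In part 3, $V$ is constant and $\nabla R=0$, so $D_j=0$. The curvature operator of a compact symmetric space is nonnegative. Hence there are skew-symmetric matrices $A_\alpha$ with
$$R(v,w)=\sum_\alpha\langle A_\alpha v,w\rangle A_\alpha^{\mathsf T},\qquad\sum_\alpha A_\alpha^{\mathsf T}A_\alpha=\mathrm{Ric}=\rho I.$$
Let $X$ be the matrix with columns $v_i$. The map in the second condition of (2) is $X\mapsto\sum_\alpha A_\alpha XA_\alpha$. For any matrix $Y$,
$$\Big|\sum_\alpha\langle A_\alpha XA_\alpha,Y\rangle\Big|\le\Big(\sum_\alpha|A_\alpha X|^2\Big)^{1/2}\Big(\sum_\alpha|YA_\alpha^{\mathsf T}|^2\Big)^{1/2}=\rho|X||Y|.$$
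So (2) holds with $K=\rho$.

In part 4, spin $x_i\in\{-1,1\}$ flips at rate $\big(1+\exp(2\beta x_i\sum_{j\sim i}x_j)\big)^{-1}$. These rates satisfy (3) with $K=12d\beta+1$. Bauerschmidt and Dagallier [5, Theorem 1.1] bound the log-Sobolev constant for the form $\sum_i\int|\partial_ig|^2d\mu$ from below in terms of $\beta$, $d$ and the susceptibility. For $\beta<\beta_c$ the susceptibility is bounded uniformly in the volume [1]. Our rates are bounded below, so $\mathrm{LSI}(\rho)$ holds with $\rho=\rho(\beta,d)>0$. ∎

## 7. Proof of Theorem 4

A long interval on which $V''$ is large delivers the diffusion to a prescribed place at a prescribed time, with very small spread. The next lemma makes this precise.

**Lemma 9.** *Let $V$ be smooth and convex on $\mathbb R$, with $\int e^{-V}=1$. Let $k,t>0$ and $s^2=(1-e^{-4kt})/k$. Suppose that $b=V'(R)\ge\sqrt k$ and that $V''=k$ on $[R,\,R+6e^{2kt}b/k]$. Then there is $\eta\ge e^{V(R)}/(8s)$ with*
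$$S_t(\eta)\ge\frac c{1+bs}.$$

*Proof.* On the given interval, $V'(x)=k(x-x_*)$ with $x_*=R-b/k$. Let $B$ be a Brownian motion and put
$$M_\tau=\sqrt2\int_0^\tau e^{k\theta}dB_\theta,\qquad Z_\tau=x_*+e^{-k\tau}\big(4e^{2kt}b/k+M_\tau\big).$$
Then $dZ=-k(Z-x_*)d\tau+\sqrt2\,dB$. Let $X$ solve $dX=-V'(X)d\tau+\sqrt2\,dB$ with $X_0=Z_0$.

Since $\mathbb EM_{2t}^2=e^{4kt}s^2$, Kolmogorov's inequality shows that the event
$$\mathcal A=\Big\{\sup_{\tau\le2t}|M_\tau|\le2e^{2kt}s\Big\}$$
has probability at least $3/4$. We have $s\le k^{-1/2}\le b/k$. So on $\mathcal A$,
$$2b/k\le Z_\tau-x_*\le6e^{2kt}b/k\qquad(0\le\tau\le2t).$$
Thus, on $\mathcal A$, the process $Z$ stays in the given interval and $X=Z$ up to time $2t$. In particular $X_{2t}$ lies in the interval $I$ of length $4s$ centred at $x_*+4b/k$. On $I$ we have $V\ge V(R)$ and $0<V'\le6b$.

Let $\varrho$ be the Lebesgue density of the measure $\mathbb P(\mathcal A,\ X_{2t}\in\cdot)$. It is supported in $I$ and has mass at least $3/4$. Since $Z_{2t}$ is Gaussian with variance $s^2$, we have $\varrho\le1/(2s)$. The set $E=\{\varrho\ge1/(8s)\}$ carries mass at least $1/4$, so $|E|\ge s/2$.

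Divide $I$ into $N=\lceil bs\rceil$ equal intervals. On each of them $V$ oscillates by at most $24$. One of them, $J$, satisfies $|E\cap J|\ge s/(2N)$. Put $\eta=\min_Je^V/(8s)$.

Let $h$ be the density of $X_t$ with respect to $\mu$. Then $P_th$ is the density of $X_{2t}$, so $P_th\ge\varrho e^V\ge\eta$ almost everywhere on $E\cap J$. Therefore
$$S_t(\eta)\ge\eta\,\mu(E\cap J)\ge\frac{e^{-24}}{16N}.$$
Since $N\le1+bs$, the lemma follows. ∎

*Proof of Theorem 4.* Start with $V(x)=\rho x^2/2$ on $(-\infty,0]$ and extend $V$ to the right in stages $j=1,2,\dots$. Stage $j$ has three steps.

1. Continue with $V''=\rho$ up to a point $r_j$ where $\beta_j:=V'(r_j)\ge\max\{j,\sqrt K\}$ and $V(r_j)\ge\beta_j^2/(3\rho)$. Such a point exists because $V/V'^2\to1/(2\rho)$ along a quadratic.
2. Put $k_j=K$ for part (a), and $k_j=\beta_j^2$ for part (b). Raise $V''$ smoothly and monotonically to $k_j$ on $[r_j,R_j]$, where $R_j=r_j+1/\beta_j$. Since $k_j\le\beta_j^2$, we have $b_j:=V'(R_j)\in[\beta_j,2\beta_j]$.
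3. Keep $V''=k_j$ on an interval of length $6e^{2k_jj}b_j/k_j$. Then lower $V''$ smoothly and monotonically to $\rho$ on an interval of length one.

Finally, add a constant to $V$ so that $\int e^{-V}=1$.

Fix $t>0$. For $j\ge t$, Lemma 9 applies at $R_j$, with $s_j^2\le\min\{1/k_j,\,4t\}$. It gives levels $\eta_j$ such that
$$\log\eta_j\ge\frac{\beta_j^2}{3\rho}-O(1),\qquad S_t(\eta_j)\ge\frac c{1+2\beta_js_j},$$
where the $O(1)$ term does not depend on $j$. In particular $\eta_j\to\infty$.

In part (a), $s_j=s$ is independent of $j$ and $s^{-2}\ge(K+1/t)/5$. Hence
$$\liminf_{j\to\infty}\sqrt{\log\eta_j}\;S_t(\eta_j)\ge\frac c{2s\sqrt{3\rho}}\ge\frac{c}{2\sqrt{15}}\Big(\frac{K+1/t}\rho\Big)^{1/2}.$$
In part (b), $\beta_js_j\le1$, so $S_t(\eta_j)\ge c/3$. ∎
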